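\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal D}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\fR}{\mathfrak R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sO}{\mathsf O}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}

\title{An Eyring--Kramers Law for the Viscosity of the Rotor Chain\\
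with Conservative Collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the low-temperature asymptotics of the Green--Kubo viscosity of
the infinite rotor chain with random collisions that conserve energy and
momentum. At every positive collision rate, the viscosity equals
$[1+o(1)]\,Te^{2/T}/(2\pi\mu)$ as the temperature $T$ tends to zero. The
exponent is the energy of a phase slip. The constant $\mu$ is the top Lyapunov
exponent of the random Lorentz matrices that describe the chain near a
slipping bond. We also show that the thermal conductivity grows exponentially
in $1/T$, with activation energy between $1/11$ and $1$, hence at most half
that of the viscosity. The proof tests the resolvent equation against a
saddle profile and controls the remainder by hypocoercive estimates that are
uniform in the volume.
\end{abstract}

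\tableofcontents

\section{Introduction}

The \textit{rotor chain} is the standard example of a one-dimensional lattice
that conserves momentum and is nevertheless observed to conduct heat normally
\cite{GLPV,GS}. In terms of the relative angles $r_x\in\R/2\pi\Z$ and the
angular momenta $v_x\in\R$, its equations of motion are
\begin{equation}\label{eq:rotor}
\dot r_x=v_{x+1}-v_x,\qquad
\dot v_x=V'(r_x)-V'(r_{x-1}),\qquad V(r)=1-\cos r .
\end{equation}
Its macroscopic behavior is expected to be governed by two coefficients, the
viscosity (or momentum diffusivity) $\eta(T)$ and the thermal conductivity
$\kappa(T)$ \cite{IOS}. The accepted explanation of normal transport is that
the stretch $\sum_xr_x$, with $r_x$ read in $(-\pi,\pi]$, is not conserved
\cite{DD,Spohn}. It jumps at each \textit{phase slip}, when one angle crosses
the barrier $V(\pi)=2$. At low temperature phase slips are rare, so both
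coefficients should diverge.

The form of this divergence has been debated since the first simulations.
Giardin\`a, Livi, Politi, and Vassalli \cite{GLPV} measured
$\kappa\approx e^{1.2/T}$, while their scaling argument gave $e^{0.8/T}$.
Gendelman and Savin \cite{GS} reported a transition to anomalous conduction at
a positive temperature. Li, Li, and Li \cite{LLL} fitted both coefficients by
the power law $T^{-3.2}$. Das and Dhar \cite{DD} argued from a
single-particle picture that the stretch relaxes on the Kramers time scale
$e^{2/T}$.

Rigorous work on such chains usually adds a noise that acts on the momenta
and preserves the conservation laws. Basile, Bernardin, and Olla \cite{BBO}
computed the conductivity of the resulting harmonic chain, and for anharmonic
chains they obtained upper bounds that grow with the system size. On the side
of metastability, the Eyring--Kramers law gives sharp transition times for
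reversible diffusions in fixed dimension \cite{BEGK}. For overdamped rings of
rotors, Cosco and Shapira \cite{CS} studied the metastability of the winding
number, and Berglund, Medvedev, and Simpson \cite{BMS} proved an
Eyring--Kramers law for transitions between twisted states. These results
concern finite systems in contact with a thermostat. We know of no earlier
proof of an activation law for a transport coefficient of the infinite chain.

The present paper studies \eqref{eq:rotor} with the three-particle collisions
of \cite{BDLLOP}, the jump version of the noise of \cite{BBO}. At rate
$\gamma>0$, each triple of consecutive momenta is resampled uniformly, given
its total momentum and kinetic energy. Collisions do not move the angles. We
prove that
\begin{equation}\label{eq:intro}
\eta(T)=[1+o(1)]\,\frac{T}{2\pi\mu}\,e^{2/T},\qquad
e^{(1/11-o(1))/T}\le\kappa(T)\le e^{(1+o(1))/T},
\end{equation}
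as $T\downarrow0$, where $\mu=\mu(\gamma)>0$. The infinite-volume and
long-time limits are taken first. The first formula settles the problem for
the viscosity of this model. The second establishes Arrhenius growth of the
conductivity but does not identify the exponent. The Hamiltonian case
$\gamma=0$ is not covered.

\subsubsection*{Reduction strategy}
A Green--Kubo coefficient has the form $\Lambda(j)$, where $j$ is a current
and $\Lambda$ is integration against the solution of a resolvent equation. We
test this equation against a copy of the stretch whose jump at $r=\pi$ is
replaced by an approximate committor of the linearized dynamics. The use of a
single saddle test function in a weak identity is due to Lee and Seo
\cite{LS}; see \cite{LRS,WZ} for hypoelliptic diffusions. We then expand the
result in products of forces and momenta. The term with a single force gives
the viscosity, and all other terms are negligible.

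\subsubsection*{Contributions}
\begin{itemize}
\item We identify the saddle rate as a Lyapunov exponent. The Gibbs mass that
crosses the barrier under a Lorentz matrix is proportional to the logarithm of
its norm (Proposition~\ref{prop:current}).
\item We prove a local expansion for $\Lambda$ whose error constant is
uniform in the temperature and polynomial in the size of the support
(Proposition~\ref{prop:expansion}).
\item We deduce \eqref{eq:intro}. For the chain with collisions this rules
out both a power law and a low-temperature phase with infinite Green--Kubo
conductivity.
\end{itemize}

\subsubsection*{Technical novelty relative to the finite-dimensional case}
In \cite{LS,LRS,WZ} the errors are integrated against a committor, which is
bounded by one. Here the resolvent is extensive, and its Dirichlet form
controls only rearrangements of momenta. We recover control in the angles
through test functions linear in the momenta, as in hypocoercivity \cite{DMS}.
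Because of the conservation laws, each such step leaves a remainder with one
more centered factor. After finitely many steps there are enough factors to
spread the remainder to infinity at finite cost. A related grading by degree
is used for exclusion processes in \cite{LY}.

\subsubsection*{Organization}
Section~\ref{sec:main} states the results and constructs $\Lambda$.
Section~\ref{sec:saddle} treats the saddle. Section~\ref{sec:proof} states the
local estimates and proves the two theorems, and Section~\ref{sec:conclude}
lists what remains open. Appendix~\ref{app:gap} proves a spectral gap at the
saddle, and Appendix~\ref{app:local} proves the local estimates.

\section{Setting, Main Results, and Resolvent Framework}\label{sec:main}

\subsection{The Model}

Fix $\gamma>0$ and let $0<T\le1$. We use the scaled quantities
\[
p_x=\frac{v_x}{\sqrt T},\qquad \phi_x=\frac{\sin r_x}{\sqrt T},\qquad
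D_x=\sqrt T\,\partial_{r_x},
\]
and call $\phi_x$ a \textit{force}. Under the Gibbs measure all variables are
independent, $p_x$ is standard Gaussian, and $r_x$ has density proportional
to $e^{-V/T}$.

For a finite set $I$ of sites, let $\sO_I$ be the group of orthogonal maps of
$(p_x)_{x\in I}$ that fix the vector $(1,\dots,1)$. Let $\Pi_IF$ be the
Haar average of $F\circ O$ over $O\in\sO_I$, and set
$\Pi_x=\Pi_{\{x-1,x,x+1\}}$. On the ring $\Z/N\Z$ the generator is
$L=A+\gamma S$, where
\[
A=\sum_x\big[(p_{x+1}-p_x)D_x+(\phi_x-\phi_{x-1})\partial_{p_x}\big],\qquad
S=\sum_x(\Pi_x-1).
\]
The Gibbs measure is invariant, and the adjoint of $L$ is $L^*=-A+\gamma S$.

\begin{definition}[Green--Kubo coefficients]\label{def:GK}
Let $\tau_x$ be the shift by $x$. For $j=\phi_0$ or
$j=\frac12(p_0+p_1)\phi_0$, set $J=\sum_x\tau_xj$ and
\[
\Gamma_{N,\lambda}=\frac1N\big\langle J,(\lambda-L)^{-1}J\big\rangle
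=\frac1N\int_0^\infty e^{-\lambda t}\langle J,e^{tL}J\rangle\,dt .
\]
Take a limit point as $N\to\infty$, and then a limit point in $[0,\infty]$ as
$\lambda\downarrow0$. The result is denoted by $\eta(T)$ for the first choice
of $j$ and by $\kappa(T)$ for the second.
\end{definition}

These are the Green--Kubo integrals of the Hamiltonian momentum and energy
currents, normalized as in \cite{IOS}. All statements below hold for every
choice of limit points.

\subsection{Notation and Conventions}

The symbols $\E$, $\langle\cdot,\cdot\rangle$, $\|\cdot\|_q$, and
$\|\cdot\|=\|\cdot\|_2$ refer to the Gibbs measure, and $\bE$ is expectation
over collisions. A function is \textit{supported} in $I$ if it depends only
on $(r_x,p_x)_{x\in I}$, and \textit{local} if $I$ can be taken finite. For
local $F$ we write $\la j,F\ra=\sum_x\langle\tau_xj,F\rangle$, a finite sum.
Constants $c,C>0$ depend only on $\gamma$ and on their subscripts.

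For a function $\xi$ of the angles, let
$\|\xi\|_{H^1}^2=\|\xi\|^2+\sum_x\|D_x\xi\|^2$. We have $D_x^*=\phi_x-D_x$ and
$\|D_x^*\xi\|^2=\|D_x\xi\|^2+\E[\xi^2\cos r_x]$. Therefore
\begin{equation}\label{eq:force}
\|\phi_x\|\le1,\qquad \|\phi_x\xi\|\le2\|\xi\|_{H^1}.
\end{equation}
Set $Z_\pm=\int_{-\pi}^\pi e^{\pm V/T}dr$ and
\[
\fR=\frac{Z_+Z_-}{(2\pi)^2}=[1+o(1)]\frac{T}{2\pi}e^{2/T},\qquad
\sigma(r)=\frac{2\pi}{Z_+}e^{V(r)/T}.
\]
Let $\chi$ be the odd periodic function with $D\chi=1-\sigma$. This is the
corrector behind the Lifson--Jackson formula \cite{LJ}. We write
$\sigma_x=\sigma(r_x)$ and $\chi_x=\chi(r_x)$. Direct computation gives
$\fR\le e^{2/T}$, $\sigma+|\chi|\le CT^{-1/2}$, and
\begin{equation}\label{eq:sigma}
D^*\sigma=0,\qquad D^*D\chi=\phi,\qquad
\E\sigma=\E\sigma^2=\fR^{-1},\qquad \E[\phi\chi]=1-\fR^{-1}.
\end{equation}

\subsection{Main Results}

Near the saddle where bond $0$ slips, put $y_0=(r_0-\pi)/\sqrt T$ and
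$y_x=r_x/\sqrt T$ for $x\ne0$. The linearized equations are
\begin{equation}\label{eq:linear}
\dot y_x=p_{x+1}-p_x,\qquad \dot p_x=s_xy_x-s_{x-1}y_{x-1},\qquad
s_0=-1,\quad s_x=1\ \ (x\ne0).
\end{equation}

\begin{definition}[Saddle exponent]\label{def:mu}
The \textit{$m$-chain}, $m\ge6$, has the variables $p_x$, $|x|\le m$, and
$y_x$, $-m\le x<m$. It follows \eqref{eq:linear} with $y_m=y_{-m-1}=0$. In
addition, for each $|x|<m$, an independent Haar element of
$\sO_{\{x-1,x,x+1\}}$ is applied at rate $\gamma$. Let $M_t$ be the random
matrix of this evolution, and set
\[
\mu_m=\lim_{t\to\infty}\frac1t\,\bE\log\|M_t\|_{\rm op}.
\]
\end{definition}

\begin{theorem}[Eyring--Kramers law for the viscosity]\label{thm:eta}
For every $\gamma>0$, the limit $\mu=\lim_m\mu_m$ exists in $(0,2]$, and
$|\mu_m-\mu|\le Ce^{-cm}$. As $T\downarrow0$,
\[
\eta(T)=[1+o(1)]\,\frac{T}{2\pi\mu}\,e^{2/T}.
\]
\end{theorem}

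\begin{theorem}[Arrhenius bounds for the conductivity]\label{thm:kappa}
For every $\gamma>0$,
\[
\frac1{11}\le\liminf_{T\downarrow0}T\log\kappa(T)
\le\limsup_{T\downarrow0}T\log\kappa(T)\le1 .
\]
\end{theorem}

The proofs are in Subsections~\ref{sec:eta} and~\ref{sec:kappa}. We have not
tried to optimize the constant $1/11$.

\begin{remark}[Comparison with the Hamiltonian saddle]
Without collisions, \eqref{eq:linear} on $\Z$ has the growing solution
$s_xy_x=3^{-|x|}e^{2t/\sqrt3}$. Formally setting $\mu=2/\sqrt3$ gives
$\eta\approx\sqrt3\,Te^{2/T}/(4\pi)$ for the Hamiltonian chain. This is only a
heuristic, since our estimates are not uniform as $\gamma\downarrow0$.
\end{remark}

\subsection{The Resolvent Functional}

Let $\iota$ be the reflection $(r_x,p_x)_x\mapsto(-r_{-x-1},p_{-x})_x$.

\begin{proposition}[Resolvent functional]\label{prop:Lambda}
Fix one of the two currents $j$, a number $\lambda\in(0,1]$, and a limit point
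$\Gamma$ of $\Gamma_{N,\lambda}$ as $N\to\infty$. Set
$\calD=(1+\Gamma)^{1/2}$. There is a linear functional $\Lambda$ on local
$L^2$ functions such that $\Lambda(j)=\Gamma$ and:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Lambda(\tau_xF)=\Lambda(F)$ and $\Lambda(F\circ\iota)=-\Lambda(F)$;
\item $|\Lambda(F-\Pi_xF)|\le\gamma^{-1/2}\calD\|F\|$;
\item $\Lambda(L^*f)=\lambda\Lambda(f)-\la j,f\ra$ for every smooth local $f$
whose first derivatives grow at most polynomially;
\item $|\Lambda(F)|\le(2n/\lambda)^{1/2}\calD\|F\|$ if $F$ is supported in
$n$ consecutive sites.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u=(\lambda-L)^{-1}J$. The generator commutes with shifts and with
$\iota$, and $J\circ\iota=-J$. Hence $u$ is shift invariant, odd under
$\iota$, and centered. Moreover $\Gamma_{N,\lambda}\le1/\lambda$, and
\[
\lambda\|u\|^2+\gamma N\|u-\Pi_0u\|^2=N\Gamma_{N,\lambda}.
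\]
Thus $F\mapsto\langle u,F\rangle$ satisfies (a)--(c), with
$\Gamma_{N,\lambda}$ in place of $\Gamma$. It also satisfies (d), because
$\langle u,F\rangle=N^{-1}\langle u,\sum_x\tau_x(F-\E F)\rangle$ and the sum
has norm at most $(2nN)^{1/2}\|F\|$. By (d) and a diagonal argument, these
functionals converge along a subsequence on which
$\Gamma_{N,\lambda}\to\Gamma$.
\end{proof}

From now on, (a)--(d) refer to this proposition. No constant $C$ below depends
on $\lambda$.

\section{Saddle Current Asymptotic}\label{sec:saddle}

\subsection{Linear Saddle Reduction}

The flow \eqref{eq:linear} and the collisions preserve the Lorentz form
\[
Q(z)=-y_0^2+\sum_{x\ne0}y_x^2+\sum_xp_x^2,\qquad z=(y,p).
\]
They therefore preserve the infinite measure $\nu$, defined as the product of
$(2\pi)^{-1/2}e^{y_0^2/2}dy_0$ and standard Gaussian laws for all other
coordinates. The entry of $M_t$ in position $(y_0,y_0)$ is continuous in $t$,
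so it has the form $\cosh\rho_t$ with $\rho_t\ge0$. By the polar decomposition
of Lorentz matrices,
\begin{equation}\label{eq:boost}
\|M_t\|_{\rm op}=e^{\rho_t},\qquad
y_0(M_tz)=y_0\cosh\rho_t+\hat y\sinh\rho_t,
\end{equation}
where $\hat y$ is a random unit linear combination of the other coordinates.
The drift matrix $\sA$ of the $m$-chain has Euclidean norm at most $2$, so
$\rho_t\le2t$. Let $P_tF=\bE[F\circ M_t]$.

\begin{lemma}[Uniform gap at the saddle]\label{lem:gap}
For all $m\ge6$ and $t\ge0$, the norm of $P_t$ on $L^2(\nu)$ is at most
$Ce^{-ct}$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:gap}.
\end{proof}

\subsection{Gaussian Current and Lyapunov Exponent}

Let $\Phi$ be the standard normal distribution function evaluated at $y_0$.
Put $\psi=e^{-y_0^2/2}$ and $h=(p_1-p_0)\psi$. Then $\|\psi\|_\nu=1$ and
$\|h\|_\nu^2=2$.

\begin{proposition}[Gaussian saddle current]\label{prop:current}
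For every $m\ge6$,
\[
\mu_m=\int_0^\infty\langle h,P_th\rangle_\nu\,dt,\qquad c\le\mu_m\le2 .
\]
\end{proposition}

\begin{proof}
Collisions do not change $y_0$, so
$\Phi\circ M_t-\Phi=(2\pi)^{-1/2}\int_0^th\circ M_u\,du$. By the invariance of
$\nu$ and Lemma~\ref{lem:gap},
\begin{equation}\label{eq:variance}
\bE\|\Phi\circ M_t-\Phi\|_\nu^2
=\frac1\pi\int_0^t(t-u)\langle h,P_uh\rangle_\nu\,du
=\frac t\pi\int_0^\infty\langle h,P_uh\rangle_\nu\,du+\calO(1).
\end{equation}
Since $\Phi-\mathbf 1_{\{y_0>0\}}\in L^2(\nu)$, replacing $\Phi$ by this
indicator changes the square root of the left-hand side by $\calO(1)$.

By \eqref{eq:boost}, $y_0(z)$ and $y_0(M_tz)$ have opposite signs exactly when
\[
(y_0,\hat y)=(-R\sinh\alpha,\ R\cosh\alpha),\qquad R\ne0,\quad0<\alpha<\rho_t .
\]
This set has $\nu$-measure
\[
\frac1{2\pi}\int_0^{\rho_t}\!\!\int_\R|R|e^{-R^2/2}\,dR\,d\alpha
=\frac{\rho_t}\pi .
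\]
Dividing \eqref{eq:variance} by $t$ gives the formula for
$\mu_m=\lim_t\bE\rho_t/t$.

The upper bound follows from $\rho_t\le2t$. For the lower bound,
\eqref{eq:boost} gives
$\langle\psi,\psi\circ M_t\rangle_\nu=1/\cosh\rho_t$. Hence
$\bE e^{-\rho_t}\le\langle\psi,P_t\psi\rangle_\nu\le Ce^{-ct}$, and Jensen's
inequality yields $\bE\rho_t\ge ct-C$.
\end{proof}

\subsection{Saddle Test Function}

Let $L_m$ be the generator of the $m$-chain. Let $L_\infty$ be that of
\eqref{eq:linear} with collisions on all of $\Z$, acting on local functions.
Their adjoints with respect to $\nu$ are obtained by reversing the drift.

\begin{lemma}[Approximate saddle profile]\label{lem:profile}
There is a smooth, compactly supported function $g$ of the variables of the
$m$-chain such that
\[
\|h-L_\infty^*g\|_\nu+|\langle g,h\rangle_\nu+\mu_m|\le Ce^{-cm}.
\]
\end{lemma}

\begin{proof}
Let $\widetilde M_t$ be the matrices with reversed drift, and set
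\[
g_t=-\int_0^tP_u^*h\,du=\sqrt{2\pi}\,\big(\bE[\Phi\circ\widetilde M_t]-\Phi\big).
\]
This function is smooth, belongs to $L^2(\nu)$, and satisfies
$L_m^*g_t=h-P_t^*h$. By Lemma~\ref{lem:gap} and
Proposition~\ref{prop:current},
\[
\|h-L_m^*g_t\|_\nu+|\langle g_t,h\rangle_\nu+\mu_m|\le Ce^{-ct}.
\]

The function $W=\sum_xe^{-|x|}(y_x^2+p_x^2)$ satisfies $L_m^*W\le CW$. Starting
from the unit vector in the direction $p_x$, we find that the entry of
$\widetilde M_t$ in position $(y_0,p_x)$ has second moment at most
$e^{Ct-|x|}$. Since $\|\psi\circ\widetilde M_t\|_\nu=1$, it follows that
$\|\partial_{p_x}g_t\|_\nu\le e^{Ct-|x|/2}$. Now
\[
(L_\infty^*-L_m^*)g_t
=(y_{-m-1}\partial_{p_{-m}}-y_m\partial_{p_m})g_t
+\gamma\sum_{|x|\in\{m,m+1\}}(\Pi_x-1)g_t .
\]
The projection $\Pi_x$ fixes functions that do not depend on
$p_{x-1},p_x,p_{x+1}$. By the Gaussian Poincar\'e inequality, the right-hand
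side thus has norm at most
$C\sum_{|x|\ge m-1}\|\partial_{p_x}g_t\|_\nu\le Ce^{Ct-m/2}$. Taking $t$ to be
a small multiple of $m$ proves the estimate for $g_t$.

Finally, multiply $g_t$ by a smooth cutoff $\theta(|z|/R)$ in the variables
of the $m$-chain, with $\theta=1$ on $[0,1]$. The drift applied to this cutoff
is bounded by $C(1+|y_m|+|y_{-m-1}|)\mathbf 1_{\{|z|\ge R\}}$, and only
finitely many $\Pi_x$ act nontrivially. As $R\to\infty$, the product and its
image under $L_\infty^*$ therefore converge in $L^2(\nu)$ to $g_t$ and
$L_\infty^*g_t$.
\end{proof}

We now transfer the profile to the rotor chain.

\begin{proposition}[Global test function]\label{prop:test}
Fix $m\ge6$. For small $T$ there is a smooth function $f$ with bounded
derivatives, supported in $[-m,m]$, such that $L^*f=p_0-p_1+F$ and, as
$T\downarrow0$,
\begin{align}
\la\phi_0,f\ra&=1+o(1),\label{eq:test1}\\
\fR^{1/2}\|F\|+\Big|\fR\sum_x\E[F\chi_x]+\mu_m\Big|
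&\le Ce^{-cm}+o(1),\label{eq:test2}\\
\|F\|_q&\le C_mT^{-1}e^{-2/(qT)},\qquad1\le q\le2.\label{eq:test3}
\end{align}
\end{proposition}

\begin{proof}
Take $g$ from Lemma~\ref{lem:profile}. Let $g^T=(2\pi/T)^{1/2}g$, evaluated at
$y_0=(r_0-\pi)/\sqrt T$ and $y_x=r_x/\sqrt T$ for $x\neq0$. For small $T$
this is a smooth function of the angles and momenta. Set
\[
f=\chi_0-g^T,\qquad\text{so that}\qquad F=(p_1-p_0)\sigma_0-L^*g^T .
\]
Both $g^T$ and $L^*g^T$ are bounded by $C_m/T$. They vanish unless
$|r_0-\pi|\le C_m\sqrt T$, an event of probability at most $C_me^{-2/T}$.
Together with \eqref{eq:sigma}, this proves \eqref{eq:test1} and
\eqref{eq:test3}.

In the coordinates $y$, the following limits hold uniformly on compact sets.
The Gibbs density multiplied by $e^{2/T}$ tends to the density of $\nu$,
$(T/2\pi)^{1/2}\sigma_0$ tends to $\psi$, and $\phi_x$ tends to $s_xy_x$.
The forces $\phi_m$ and $\phi_{-m-1}$ enter $F$ linearly. They are
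independent of the other variables, centered, and have variance tending to
one. Finally, $\fR\|(p_1-p_0)\sigma_0\|^2=2=\|h\|_\nu^2$. Expanding the square,
we obtain $\fR\|F\|^2\to\|h-L_\infty^*g\|_\nu^2$.

The first term of $F$ is odd in $p$, hence orthogonal to every $\chi_x$. Since
$L\chi_x=(p_{x+1}-p_x)(1-\sigma_x)$ and the sum of $p_{x+1}-p_x$ telescopes,
\[
\sum_x\E[F\chi_x]=\sum_x\big\langle g^T,(p_{x+1}-p_x)\sigma_x\big\rangle .
\]
The term $x=0$ equals $\fR^{-1}(\langle g,h\rangle_\nu+o(1))$. The finitely
many other nonzero terms are bounded by $C_mT^{-1}e^{-2/T}\fR^{-1}$, because
$r_x$ and $r_0$ are independent. Lemma~\ref{lem:profile} now gives
\eqref{eq:test2}.
\end{proof}

\section{Local Reduction and Proofs of the Main Theorems}\label{sec:proof}

\subsection{Local Reduction Estimates}

The four statements of this subsection are proved in
Appendix~\ref{app:local}. They hold for both currents, and by (a) they may be
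translated along the lattice. We assume $m\ge2$ and fix $K=16$.

A \textit{spectator} is a smooth local function $G$, polynomial in the momenta
and supported in $(-\infty,-6]$. Its size is
\[
[G]=\|G\|+\|L^*G\|.
\]
Throughout, $G$ denotes a spectator; the choice $G=1$ is allowed. A
\textit{monomial of type $(k,d)$} is a product
\[
B=\phi_{x_1}\cdots\phi_{x_k}H(p),
\]
where the $x_i$ are distinct and $H$ is a product of normalized Hermite
polynomials in distinct momenta, of total degree $d$. It is \textit{short} if
$k,d<K$.

\begin{lemma}[Rearranging momenta]\label{lem:collision}
Let $I$ be an interval of $n\ge3$ sites and let $O\in\sO_I$. For every local
$F\in L^2$,
\[
|\Lambda(F-F\circ O)|+|\Lambda(F-\Pi_IF)|\le Cn^3\calD\|F\| .
\]
If $f$ is as in \textup{(c)} and $\Pi_If=0$, then
$|\Lambda(L^*f)|\le Cn^3\calD\|f\|$.
\end{lemma}

\begin{lemma}[High degree]\label{lem:degree}
If $F\in L^2$ is supported in $[0,m]$ and its Hermite expansion in $p$ has no
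term of degree less than $K$, then
$|\Lambda(GF)|\le Cm^C\calD\|G\|\,\|F\|$.
\end{lemma}

In the next statement the error term involves only the $L^2$ norm of $a$, and
it contains no negative power of $T$. Both facts are needed for the sharp
prefactor.

\begin{proposition}[Local expansion]\label{prop:expansion}
Let $B$ be a short monomial of type $(k,d)$. Let $a$ be a smooth function of a
set $\{r_x:x\in X\}$ of angles that do not occur in $B$. Suppose that both are
supported in $[0,m]$. Then
\begin{align*}
\Lambda(GaB)={}&(\E a)\,\Lambda(GB)+\sum_{x\in X}\E[a\chi_x]\,\Lambda(G\phi_xB)\\
&+\sum_{B'}c_{B'}\Lambda(GB')+\calO\big(m^C\calD[G]\,\|a\|\big).
\end{align*}
The $B'$ are short monomials supported in $[0,Cm]$, of types $(k+i,d+2l)$ with
$i,l\ge0$ and $i+2l\ge2$. For $1<q\le2$,
\[
\sum_{B'}|c_{B'}|\le C_q(m/T)^C\|a\|_q .
\]
If $a$ is odd under $r\mapsto-r$, then only odd values of $i$ occur.
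\end{proposition}

\begin{proposition}[Bounds on monomials]\label{prop:monomial}
Let $B$ be a short monomial of type $(k,d)$ supported in $[0,m]$, and let
$\eps>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $k=0$, then $|\Lambda(B)|\le C_m\calD$.
\item If $k\ge1$, then $|\Lambda(GB)|\le C_{m,\eps}e^{(1+\eps)/T}\calD[G]$.
\item If $k\ge1$, $k+d\ge2$, and $G$ is supported in
$(-\infty,-e^{1/(5T)}]$, then for $T\le T_0(m)$,
\[
|\Lambda(GB)|\le C_{m,\eps}e^{(10/11+\eps)/T}\calD[G].
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of the Eyring--Kramers Law}\label{sec:eta}

\begin{proof}[Proof of Theorem~\ref{thm:eta}]
Here $j=\phi_0$, so $\Gamma=\Lambda(\phi_x)$ for every $x$. There are three
steps.

\emph{Step 1 (a priori bound).}
Proposition~\ref{prop:monomial}(ii) gives $\Gamma\le Ce^{2/T}(1+\Gamma)^{1/2}$.
For fixed $T$, the numbers $\Gamma$ and $\calD$ are therefore bounded
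uniformly in $\lambda$. By (d), $\lambda\Lambda(f)\to0$ as $\lambda\downarrow0$
for every fixed local $f$.

\emph{Step 2 (expansion).}
Fix $m$ and take $f,F$ from Proposition~\ref{prop:test}. Expand $F$ in Hermite
polynomials of the momenta:
\[
F=\sum_{\deg H<K}a_H(r)H(p)+F_{\ge K}.
\]
The sum has at most $Cm^C$ terms, with $\|a_H\|\le\|F\|$ and
$\|a_H\|_q\le C_q\|F\|_q$. Apply Lemma~\ref{lem:degree} to $F_{\ge K}$ and
Proposition~\ref{prop:expansion} to each $a_HH$, with $G=1$. Monomials of type
$(1,0)$ arise only from $H=1$. Hence
\[
\Lambda(F)=\Gamma\sum_x\E[F\chi_x]+\sum_Bc_B\Lambda(B)+\calO(m^C\calD\|F\|),
\]
where every $B$ is covered by part (i) or part (iii) of
Proposition~\ref{prop:monomial}. By \eqref{eq:test3},
\[
\Big|\sum_Bc_B\Lambda(B)\Big|
\le C_{m,q,\eps}\,T^{-C}e^{(10/11+\eps-2/q)/T}\calD .
\]
With $q=1.01$ and $\eps=0.01$, this is $o(1)\fR^{-1/2}\calD$ as
$T\downarrow0$, uniformly in $\lambda$.

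\emph{Step 3 (conclusion).}
By (a), $\Lambda(p_0-p_1)=0$, so (c) gives
$\Lambda(F)=\lambda\Lambda(f)-\la\phi_0,f\ra$. Let $\lambda\downarrow0$ along
the sequence defining $\eta(T)$, and put $\vartheta=\eta(T)/\fR$. Step~2,
\eqref{eq:test1}, and \eqref{eq:test2} yield
\[
|1-\mu_m\vartheta|\le\big(Cm^Ce^{-cm}+o(1)\big)(1+\vartheta).
\]
Since $\mu_m\ge c$, one large value of $m$ shows that $\vartheta$ stays
bounded as $T\downarrow0$. After decreasing $c$, we then have
\[
\limsup_{T\downarrow0}|\vartheta-\mu_m^{-1}|\le Ce^{-cm}
\qquad\text{for every }m\ge6 .
\]
The number $\vartheta$ does not depend on $m$. Hence $\mu_m^{-1}$ is a Cauchy
sequence with exponential rate, $\mu_m\to\mu\in[c,2]$, and
$\vartheta\to1/\mu$. The asymptotic formula for $\fR$ completes the proof.
\end{proof}

\subsection{Proof of the Conductivity Bounds}\label{sec:kappa}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
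Now $j=\frac12(p_0+p_1)\phi_0$. Let $\ell$ be a large integer.

\emph{Step 1 (upper bound).}
The function $G=\ell^{-1}\sum_{x=6}^{\ell+5}p_{-x}$ is a spectator with
$[G]\le C\ell^{-1/2}$. Write
\[
\tfrac12(p_0+p_1)-G=\sum_{x=-1}^{\ell+4}w_x(p_{-x}-p_{-x-1}),\qquad|w_x|\le1 .
\]
By (a),
\[
\Gamma=\Lambda\Big((p_0-p_{-1})\sum_xw_x\phi_x\Big)+\Lambda(G\phi_0).
\]
The first function is annihilated by $\Pi_0$ and has norm at most
$C\ell^{1/2}$. By (b) and Proposition~\ref{prop:monomial}(ii),
\[
\Gamma\le C_\eps\calD\big(\ell^{1/2}+\ell^{-1/2}e^{(1+\eps)/T}\big).
\]
Choosing $\ell=\lceil e^{(1+\eps)/T}\rceil$ gives
$\Gamma\le C_\eps e^{(1+\eps)/T}$ uniformly in $\lambda$. This proves the
upper bound. It also shows that $\lambda\Lambda(f)\to0$ as
$\lambda\downarrow0$ for every fixed local $f$.

\emph{Step 2 (a sound-wave test function).}
Let $\omega(x)=(1-(x-1)/\ell)_+$ for $x\ge1$, extended by
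$\omega(1-x)=\omega(x)$. Put $Y=\sum_x\omega(x)p_x$ and $f=\chi_0Y$. Then
$\la j,f\ra=1-\fR^{-1}$, and
\begin{equation}\label{eq:sound}
L^*f=-(p_1-p_0)Y+(p_1-p_0)\sigma_0Y+\gamma\chi_0SY
-\frac1\ell\sum_{x=1}^\ell\chi_0(\phi_x-\phi_{-x}).
\end{equation}
By (a), $\Lambda(p_xp_y)=0$ for all $x,y$, so the first term contributes
nothing. The second changes sign when $p_0$ and $p_1$ are exchanged. By
Lemma~\ref{lem:collision}, it contributes at most $C\calD(\ell/\fR)^{1/2}$.

For the third term, $(\Pi_x-1)Y=(\Pi_x-1)Y_x$, where
$Y_x=\sum_{|y-x|\le1}(\omega(y)-\omega(x))p_y$. These functions have norm at
most $C/\ell$, and only $\calO(\ell)$ of them are nonzero. The $\chi_x$ are
independent and centered, and $\|\chi\|\le C$ by the Poincar\'e inequality
\eqref{eq:poincare}. Hence (a) and (b) give
\[
|\Lambda(\chi_0SY)|\le C\calD\Big\|\sum_x\chi_{-x}\,\tau_{-x}Y_x\Big\|
\le C\calD\ell^{-1/2}.
\]

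\emph{Step 3 (the force term).}
Let $\zeta=\chi-c_*\phi$ with $c_*=\E\chi^2/\E[\phi\chi]$. For small $T$ this
function is odd and satisfies $\|\zeta\|\le C$ and $\E[\zeta\chi]=0$. By (a),
$\Lambda(\chi_0\phi_x)=-\Lambda(\chi_0\phi_{-x})$ and
$\Lambda(\phi_0\phi_{-x})=0$. The last term of \eqref{eq:sound} therefore
contributes
\[
\frac2\ell\sum_{x=1}^\ell\Lambda\big(\phi_{-x}\,\zeta(r_0)\big).
\]
The sites $x\ge e^{1/(5T)}$ combine into one spectator of size at most
$C\ell^{-1/2}$. Apply Proposition~\ref{prop:expansion} with $a=\zeta$, $B=1$,
and $q=2$. Its first two terms vanish, and the other monomials have $k\ge1$
and $k+d\ge2$. By Proposition~\ref{prop:monomial}(iii), these sites contribute
at most $C_\eps\calD\ell^{-1/2}e^{(10/11+\eps)/T}$.

For each remaining $x$, apply the same expansion with $G=\phi_{-x}$, $B=1$ if
$x\ge6$, and with $G=1$, $B=\phi_{-x}$ if $x<6$. All resulting monomials have
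$k\ge1$. By Proposition~\ref{prop:monomial}(ii), these sites contribute at
most $C_\eps\calD\ell^{-1}e^{(6/5+\eps)/T}$ in total.

\emph{Step 4 (lower bound).}
Take $\ell=\lceil e^{21/(11T)}\rceil$. Steps~2 and~3 give
$|\Lambda(L^*f)|\le C_\eps\calD e^{(-1/22+\eps)/T}$. Using (c) and letting
$\lambda\downarrow0$, we get
\[
1-\fR^{-1}\le C_\eps(1+\kappa(T))^{1/2}e^{(-1/22+\eps)/T}.
\]
Since $\eps>0$ is arbitrary, the lower bound follows.
\end{proof}

\section{Conclusion}\label{sec:conclude}

For the rotor chain with conservative collisions, the low-temperature
viscosity is determined by a single slipping bond. The barrier fixes the
exponent, and the Lyapunov exponent of the random linearization fixes the
prefactor. Heat conduction is also activated, but
$\eta(T)/\kappa(T)\ge e^{(1-o(1))/T}$.

Two questions remain open. The first is the exact activation energy of
$\kappa$. If a sound mode of wave number $k$ is damped at a rate of order
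$k^2+\fR^{-1}$, then $\kappa$ is of order $\fR^{1/2}$, so we expect the upper
bound in Theorem~\ref{thm:kappa} to be sharp. The second is the Hamiltonian
case $\gamma=0$.

\appendix

\section{Uniform Gap at the Saddle}\label{app:gap}

The argument follows the classical route from the absence of invariant
measures on projective space to a spectral gap \cite{Furstenberg,Virtser}. We
apply it in a three-dimensional subspace, which makes it uniform in $m$.

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Each $P_t$ is an average of unitary operators on $L^2(\nu)$. It suffices to
show that $P_{3\delta}$ has norm at most $1-c$ for one small $\delta>0$.

\emph{Step 1: isolating one collision.}
Consider the event that during $[0,3\delta]$ the triple centered at $0$
collides exactly once, and the triples centered at $0<|x|\le3$ do not collide.
Its probability is positive and independent of $m$. On this event the
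collision time is uniform. Let $M_t^\circ$ be the evolution with that
collision deleted, and put $\sO=\sO_{\{-1,0,1\}}$. Let $\Pi^u$ be the
orthogonal projection given by averaging over the group
$(M_u^\circ)^{-1}\sO M_u^\circ$. Then
\[
P_{3\delta}F=c_0\,\bE\big[\tfrac12(\Pi^u+\Pi^v)(F\circ M^\circ_{3\delta})\big]
+(1-c_0)P'F,
\]
where $u$ and $v$ are uniform on $[0,\delta]$ and $[2\delta,3\delta]$,
$P'$ is a contraction, and $c_0>0$ does not depend on $m$. We must bound
$\|\frac12(\Pi^u+\Pi^v)\|$ away from one. After conjugation by $M_u^\circ$,
the two groups are $\sO$ and $U^{-1}\sO U$, where
$U=M_v^\circ(M_u^\circ)^{-1}$.

\emph{Step 2: a Lorentzian subspace.}
Let $e$ be the vector with $p_1=-p_0=2^{-1/2}$ and all other coordinates zero.
The nonzero coordinates of $\sqrt2\,\sA e$ are
$(y_{-1},y_0,y_1)=(-1,2,-1)$. Those of $\sqrt2\,\sA^2e$ are
$(p_{-1},p_0,p_1,p_2)=(-1,-1,1,1)$. The remaining collisions are Euclidean
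isometries that fix $e$, $\sA e$, and $\sA^2e$. With
$t=v-u\in[\delta,3\delta]$, Duhamel's formula therefore gives
\[
Ue=e+t\sA e+\tfrac12t^2\sA^2e+\calO(t^3),
\]
uniformly in $m$ and in the collisions. Put $e'=U^{-1}e$, and write $Q$ also
for the bilinear form. For small $\delta$,
\[
Q(e,e)=Q(e',e')=1,\qquad
Q(e,e')=1+\tfrac12t^2+\calO(t^3)\ge1+\tfrac14\delta^2 .
\]
Let $E$ be spanned by $e'$ and by the plane, containing $e$, on which $\sO$
acts. The last inequality shows that $Q$ has signature $(2,1)$ on $E$. In a
$Q$-orthonormal basis of $E$ that starts with $e$, the group $\sO$ acts as the
standard $O(2)$, and $e'$ has first coordinate at least $1+\delta^2/4$. Since
$|e'|\le e^{6\delta}$, its coordinates range over a fixed compact set. The
$Q$-reflections $R$ and $R'$ in $e$ and $e'$ belong to $\sO$ and
$U^{-1}\sO U$, respectively.

\emph{Step 3: compactness.}
Suppose that the norms in Step~1 tend to one along some sequence of values of
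$m,u,v$ and of collisions. Then there are unit vectors $F_n\in L^2(\nu)$ that
are asymptotically invariant under $\sO$ and $R'$. Push $|F_n|^2\nu$ forward
to the projective plane of $E$ by the $Q$-orthogonal projection, which
commutes with these maps. Along a subsequence we obtain a probability measure
invariant under $O(2)$ and under a limiting reflection $R'$, with
$Q(e,e')>1$.

The product $RR'$ has eigenvalues $e^\alpha,1,e^{-\alpha}$ with $\alpha>0$.
Two of its eigenlines are null and one is spacelike. By Poincar\'e recurrence
the measure is carried by these three lines. But a rotation-invariant measure
can have an atom only on the timelike axis. This is a contradiction.
\end{proof}

\section{Proofs of the Local Reduction Estimates}\label{app:local}

\subsection{Operations on the Momenta}

\begin{proof}[Proof of Lemma~\ref{lem:collision}]
If $O\in\sO_{\{x-1,x,x+1\}}$, then $\Pi_x(F-F\circ O)=0$, and (b) gives
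$|\Lambda(F-F\circ O)|\le C\calD\|F\|$. By telescoping, it suffices to write
each $O\in\sO_I$ as a product of $Cn^3$ such local maps.

Adjacent transpositions are local maps. By conjugation, a map acting on any
three sites of $I$ is a product of $Cn$ local maps. Next, let $b\in\R^I$ have
zero sum and at least three nonzero entries. Choose three of them, not all of
the same sign. Rotating this triple passes through its cyclic permutations, so
at some angle one entry vanishes. After at most $n$ such rotations, only two
entries are nonzero. The reflection in $b$ is therefore conjugate to a
transposition by a product of $Cn^2$ local maps. Every element of $\sO_I$ is a
product of at most $n$ such reflections. This proves the bound for
$F-F\circ O$, and averaging over $O$ gives the bound for $F-\Pi_IF$.

If $\Pi_If=0$, then $|\Lambda(f)|\le Cn^3\calD\|f\|$. Moreover
$\la j,f\ra=\sum_x\langle(1-\Pi_I)\tau_xj,f\rangle$ has at most $n+1$ nonzero
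terms. The last assertion follows from (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
For $n>m$ put $F_n=\Pi_{[0,n)}F$. Then $\|F_n\|^2$ is the Haar average of
$\langle F,F\circ O\rangle$. Let $O'$ be the corner of $O$ indexed by $[0,m]$.
The conditional expectation of $F\circ O$ given the variables in $[0,m]$ is
obtained from $F$ by second quantization of $O'$. On Hermite degree $d$ this
operator has norm at most $\|O'\|_{\rm op}^d$ \cite[Chapter~4]{Janson}. Hence
$\langle F,F\circ O\rangle\le\|O'\|_{\rm op}^K\|F\|^2$.

Each entry of $O$ equals $1/n$ plus a multiple, of modulus at most one, of a
coordinate of a uniform unit vector in $\R^{n-1}$. Its $L^K$ norm is thus at
most $Cn^{-1/2}$. Bounding the operator norm by the Hilbert--Schmidt norm
gives
\[
\|F_n\|\le C(m^2/n)^{K/4}\|F\|=Cm^8n^{-4}\|F\| .
\]
By Lemma~\ref{lem:collision},
$|\Lambda(G(F-F_{m+1}))|\le Cm^3\calD\|G\|\,\|F\|$ and
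$|\Lambda(G(F_n-F_{2n}))|\le Cn^3\calD\|G\|\,\|F_n\|$. We sum over
$n=2^i(m+1)$ and note that $\Lambda(GF_n)\to0$ by (d).
\end{proof}

\subsection{Operations on the Angles}

Call $b\in\R^{[0,m]}$ \textit{balanced} if $\sum_xb_x=\sum_xxb_x=0$, and put
$D_b=\sum_xb_xD_x$. Let
\[
\Theta=\frac1m\sum_{x=0}^m(p_x-\bar p)^2-1,
\]
where $\bar p$ is the mean of $p_0,\dots,p_m$. This is a combination of
monomials of type $(0,2)$ whose coefficients have bounded $\ell^1$ norm.

\begin{lemma}[Moving angles]\label{lem:move}
Let $b$ be balanced, $\xi$ a smooth function of the angles, and $H$ a monomial
of type $(0,d)$ with $d<K$, all supported in $[0,m]$. Put
$\widetilde H=\tau_{m+1}H$. Then
\[
\big|\Lambda\big(G(D_b^*\xi)H\big)
-\Lambda\big(G(D_b\xi)\Theta\widetilde H\big)\big|
\le Cm^5\calD[G]\,|b|_{\ell^1}\|\xi\|_{H^1}.
\]
\end{lemma}

\begin{proof}
We may assume $|b|_{\ell^1}=1$. By Lemma~\ref{lem:collision} and
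\eqref{eq:force}, we may replace $H$ by $\widetilde H$ in the first term. Let
$I=[0,m]$ and $w_y=\sum_{x<y}b_x$. Since $b$ is balanced, $w$ is supported in
$I$ and $\sum_yw_y=0$. Set $f=\xi\widetilde H\,(w\cdot p)$. We have
\[
A(w\cdot p)=-\sum_xb_x\phi_x,\qquad
A\xi=\sum_yp_y(D_{y-1}-D_y)\xi,\qquad
\sum_yw_y(D_{y-1}-D_y)=D_b .
\]
Moreover $\Pi_I(w\cdot p)=0$, and $\Pi_I[(w\cdot p)p_y]=(1+\Theta)w_y$ for
$y\in I$. Therefore
\[
\Pi_IAf=\Big[(1+\Theta)D_b\xi-\xi\sum_xb_x\phi_x\Big]\widetilde H
=(\Theta D_b\xi-D_b^*\xi)\widetilde H .
\]
By \eqref{eq:force}, $\|f\|\le Cm^{1/2}\|\xi\|$ and
$\|Af\|\le Cm^{3/2}\|\xi\|_{H^1}$. Lemma~\ref{lem:collision} bounds
$\Lambda(G(Af-\Pi_IAf))$ as required, so it remains to bound $\Lambda(GAf)$.

No collision meets the supports of both $G$ and $f$. Hence
\[
GAf=-L^*(Gf)+fL^*G+\gamma GSf .
\]
Both $Gf$ and $fL^*G$ are products of independent factors, and both are
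annihilated by $\Pi_I$. By Lemma~\ref{lem:collision}, the first two terms
contribute at most $Cm^3\calD[G]\,\|f\|$. The third is a sum of $\calO(m)$
terms $\gamma(\Pi_x-1)(Gf)$, to which (b) applies.
\end{proof}

When $\xi$ does not depend on the angles in the support of $b$, the term with
$\Theta$ vanishes. The lemma then allows us to replace a factor
$\sum_x\alpha_x\phi_x$ by $\sum_x\alpha'_x\phi_x$ whenever $\alpha-\alpha'$ is
balanced. In particular, consider a block of $n\ge2$ consecutive sites within
distance $Cn$ of $y$. There are affine weights on this block with
\begin{equation}\label{eq:weights}
\sum_x\alpha_x=1,\qquad\sum_xx\alpha_x=y,\qquad|\alpha_x|\le C/n .
\end{equation}
We say that $\sum_x\alpha_x\phi_x$ is obtained by \textit{spreading} $\phi_y$
over the block. Its $H^1$ norm is at most $Cn^{-1/2}$.

\begin{lemma}[Many forces]\label{lem:many}
Let $B$ be a monomial of type $(K,d)$ with $d<K$. Let $\xi$ be a smooth
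function of angles that do not occur in $B$. If both are supported in $[0,m]$,
then $|\Lambda(G\xi B)|\le Cm^5\calD[G]\,\|\xi\|_{H^1}$.
\end{lemma}

\begin{proof}
Consider the scales $n=(K+1)^l(m+1)$, $l\ge0$. At scale $n$, spread the $i$th
force of $B$ over $[in,(i+1)n)$, for $1\le i\le K$. All these blocks, over all
scales, are disjoint. We pass from one scale to the next by replacing the
factors one at a time, using Lemma~\ref{lem:move}. Reaching the first scale
costs $Cm^5\calD[G]\,\|\xi\|_{H^1}$. Leaving scale $n$ costs
\[
Cn^5\,n^{-(K-1)/2}\,\calD[G]\,\|\xi\|_{H^1},
\]
because the other $K-1$ factors are independent and already spread. These
costs are summable. The function at scale $n$ has norm $\calO(n^{-K/2})$, so
its image under $\Lambda$ tends to zero by (d).
\end{proof}

\subsection{The Local Expansion}

\begin{lemma}[Poisson equation in the angles]\label{lem:poisson}
Let $a$ be a smooth function of $(r_x)_{x\in X}$, where $X\subset[0,m]$. There
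are smooth functions $\xi_x$ of the same angles with
$a-\E a=\sum_{x\in X}D_x^*\xi_x$ and $\E\xi_x=\E[a\chi_x]$. With
$a^\sharp=\sum_xD_x\xi_x$ and $1<q\le2$, they satisfy
\begin{align*}
\|\xi_x\|_{H^1}&\le C\|a\|,&\|a^\sharp\|&\le Cm\|a\|,\\
\|\xi_x\|_q&\le C_q\|a\|_q,&\|a^\sharp\|_q&\le C_qmT^{-1/2}\|a\|_q .
\end{align*}
If $a$ is even or odd, then $a^\sharp$ has the same parity and $\xi_x$ has the
opposite one.
\end{lemma}

\begin{proof}
For $0\le t\le r\le\pi$ we have
$V(r)-V(t)\ge2\sin^2\frac{r-t}2\ge2(r-t)^2/\pi^2$. For a smooth function $u$
of one angle, it follows that
\[
|u(r)-u(0)|e^{-V(r)/2T}
\le T^{-1/2}\int_0^re^{-(r-t)^2/(\pi^2T)}|Du(t)|e^{-V(t)/2T}\,dt .
\]
Young's inequality, the same bound on $[-\pi,0]$, and tensorization give
\begin{equation}\label{eq:poincare}
\|u-\E u\|^2\le C\sum_x\|D_xu\|^2,
\end{equation}
uniformly in $T$ and in the number of angles.

Let $\calL=\sum_{x\in X}D_x^*D_x$, $u=\calL^{-1}(a-\E a)$, and $\xi_x=D_xu$.
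The $L^2$ bounds follow from \eqref{eq:poincare} and Bochner's identity
\[
\|\calL u\|^2=\sum_{x,y}\|D_xD_yu\|^2+\sum_x\E[(D_xu)^2\cos r_x].
\]
The operator $e^{-t\calL}(1-\E)$ has norm at most $2$ on $L^1$ and at most
$e^{-ct}$ on $L^2$. Interpolation and integration in $t$ give
$\|u\|_q\le C_q\|a\|_q$. Write $|Du|^2=\sum_x(D_xu)^2$. By H\"older's
inequality and integration by parts,
\[
\||Du|\|_q^2\le\|u\|_q^{2-q}\,\E\big[|u|^{q-2}|Du|^2\big]
\le\frac{\|u\|_q\|\calL u\|_q}{q-1}.
\]
This bounds $\|\xi_x\|_q$. The bound on $\|a^\sharp\|_q$ follows from
$a^\sharp=\sum_x\phi_x\xi_x-(a-\E a)$. Finally, by \eqref{eq:sigma},
$\E\xi_x=\langle\phi_x,u\rangle=\langle\calL\chi_x,u\rangle=\E[a\chi_x]$. The
parity statement holds because $\calL$ commutes with $r\mapsto-r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
For $x\in X$, put
\begin{equation}\label{eq:b}
b=\delta_x-2\delta_{m+1}+\delta_{2m+2-x},\qquad
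\phi_x'=2\phi_{m+1}-\phi_{2m+2-x}.
\end{equation}
The vector $b$ is balanced, $D_b^*\xi_x=D_x^*\xi_x-\xi_x\phi_x'$, and
$D_b\xi_x=D_x\xi_x$. Apply Lemma~\ref{lem:move} on $[0,2m+2]$ to the product
of $\xi_x$ and the forces of $B$, and sum over $x$. With $\widetilde B$
denoting $B$ with its momenta shifted, we obtain
\begin{equation}\label{eq:step}
\begin{split}
\Lambda(GaB)={}&(\E a)\Lambda(GB)+\sum_{x\in X}\Lambda(G\xi_x\phi_x'B)\\
&+\Lambda(Ga^\sharp\Theta\widetilde B)+\calO\big(m^C\calD[G]\,\|a\|\big).
\end{split}
\end{equation}
Here $\phi_x'B$ is a combination of monomials of type $(k+1,d)$, and
$\Theta\widetilde B$ is a combination of monomials of type $(k,d+2)$. None of
them contains an angle indexed by $X$.

We may therefore apply \eqref{eq:step} again to each new term, as long as its
monomial is short. If the number of forces reaches $K$, the coefficient is of
the form $\xi_x$ and is controlled in $H^1$, so Lemma~\ref{lem:many} applies.
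If the degree reaches or exceeds $K$, Lemma~\ref{lem:degree} applies. In both
cases the term is absorbed into the error.

The process stops after at most $2K$ rounds. Each round enlarges the support
by a bounded factor. By Lemma~\ref{lem:poisson}, it multiplies the sum of the
$L^2$ norms of the coefficients by at most $Cm$, and the sum of their $L^q$
norms by at most $C_qmT^{-1/2}$. What remains is a combination of short
monomials, weighted by the expectations of these coefficients. This gives the
bounds on the error and on $\sum|c_{B'}|$.

The terms of type $(k+1,d)$ are $\E[a\chi_x]\Lambda(G\phi_x'B)$. By
Lemma~\ref{lem:move} we may replace $\phi_x'$ by $\phi_x$ in them, within the
stated error. If $k+1=K$, they are themselves of the order of the error, by
Lemma~\ref{lem:many}. Finally, the parity of the coefficient changes exactly
when a force is added, and odd coefficients have expectation zero.
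\end{proof}

\subsection{Bounds on Monomials}

\begin{proof}[Proof of Proposition~\ref{prop:monomial}]
\emph{Part (i).} A translate of $B\circ\iota$ is obtained from $B$ by
permuting the momenta in $[0,m]$. Since
$2\Lambda(B)=\Lambda(B-B\circ\iota)$, Lemma~\ref{lem:collision} gives the
claim.

\emph{Part (ii).} Let $\varsigma=\fR\sigma$. By \eqref{eq:sigma} and
interpolation between $L^1$ and $L^2$,
\[
\E\varsigma=1,\qquad D^*\varsigma=0,\qquad D\varsigma=\phi\varsigma,\qquad
\|\varsigma\|_q\le\fR^{1-1/q}\quad(1\le q\le2).
\]
Write $B=\phi_xB_0$ and $\varsigma_x=\varsigma(r_x)$, and take $b$ and
$\phi_x'$ from \eqref{eq:b}. Then
\[
D_b^*(1-\varsigma_x)=\phi_x-(1-\varsigma_x)\phi_x',\qquad
D_b(1-\varsigma_x)=-\phi_x\varsigma_x .
\]
Lemma~\ref{lem:move} gives
\[
\Lambda(GB)=\Lambda\big(G(1-\varsigma_x)\phi_x'B_0\big)
-\Lambda\big(G\phi_x\varsigma_x\Theta\widetilde B_0\big)
+\calO\big(C_mT^{-1/2}e^{1/T}\calD[G]\big).
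\]
Expand the first term by Proposition~\ref{prop:expansion} with
$a=1-\varsigma_x$, which satisfies $\E a=\E[a\chi_x]=0$. Expand the second
with the odd function $a=\phi_x\varsigma_x$, or use Lemma~\ref{lem:degree} if
$d+2\ge K$. The result is
\[
\Lambda(GB)=\sum_{B'}c_{B'}\Lambda(GB')+\calO\big(C_mT^{-1/2}e^{1/T}\calD[G]\big),
\qquad\sum_{B'}|c_{B'}|\le C_{m,q}T^{-C}\fR^{1-1/q}.
\]
Every $B'$ is short, supported in $[0,Cm]$, and of a type $(k',d')$ with
$k'\ge1$ and $k'+d'\ge k+d+2$. After at most $K$ iterations no monomial is
left. Hence
\[
|\Lambda(GB)|\le C_{m,q}T^{-C}\fR^{K(1-1/q)}e^{1/T}\calD[G],
\]
and we choose $q$ close to one.

\emph{Part (iii).} Let $n=\lceil e^{2/(11T)}\rceil$. If $d\ge1$, replace the
factor $H$ of $B$ by the average $Y$ of $n$ translates of $H$. We choose them
in $[-C_mn,-6]$, with supports at mutual distance at least $6$. By
Lemma~\ref{lem:collision} this costs $C_mn^3\calD[G]$. If $d=0$, then $k\ge2$,
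and we replace one force by its spreading $Y$ over $[-n-5,-6]$, as in
\eqref{eq:weights}. By Lemma~\ref{lem:move} this costs $C_mn^5\calD[G]$. For
small $T$, all sites used in these operations lie at distance at least $6$
from the support of $G$, because $2/11<1/5$.

In both cases $Y$ and $L^*Y$ are sums of $n$ centered terms of norm at most
$C_m/n$, and non-adjacent terms are independent. Thus $[Y]\le C_mn^{-1/2}$,
and $GY$ is a spectator with $[GY]\le[G][Y]$. The remaining monomial still
contains a force. Part~(ii) gives
\[
|\Lambda(GB)|\le C_{m,\eps}\big(n^5+n^{-1/2}e^{(1+\eps)/T}\big)\calD[G],
\]
which is the asserted bound.
\end{proof}

\end{document}
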